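\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\T{\mathbb T}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cO{\mathcal O}\def\cT{\mathcal T}
\def\cJ{\mathcal J}\def\cY{\mathcal Y}\def\cN{\mathcal N}\def\cB{\mathcal B}
\def\dist{\operatorname{dist}}\def\vol{\operatorname{vol}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}

\title{On the Dolgopyat--Pesin Theorem\\ in the Real-Analytic Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every closed connected real-analytic manifold of dimension $d\ge3$, with any analytic volume, carries an analytic volume-preserving diffeomorphism which is Bernoulli and has no zero Lyapunov exponent. This is the analytic counterpart of a $C^\infty$ theorem of Dolgopyat and Pesin. We follow the principle of relative robustness that Berger and Turaev used to prove Herman's positive entropy conjecture. The part of their heteroclinic links is played by a singular analytic foliation of codimension one with expanding holonomy. No dominated splitting is needed.
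\end{abstract}

\tableofcontents

\section*{Introduction}

Let $f$ be a diffeomorphism of a closed connected manifold $M$ of dimension $d$, and suppose that $f$ preserves a \emph{volume}, that is, a smooth positive density. Its \emph{Lyapunov exponents} at $x$ are the values of
\[\lambda(x,v)=\limsup_{j\to\infty}\frac1j\log\|Df^j(x)v\|,\qquad v\in T_xM\setminus\{0\}.\]
We call $f$ \emph{hyperbolic} if at almost every point none of them is zero, and \emph{Bernoulli} if it is measurably isomorphic to a Bernoulli shift.

In the $C^\infty$ category, the topology of $M$ is no obstacle to these properties. They are realized on every surface by Katok \cite{Ka79}, and on every manifold of higher dimension by Dolgopyat and Pesin \cite{DP02}. Those examples are infinitely tangent to the identity along a skeleton of $M$, so they are never analytic. Nothing guarantees that their analytic approximations are ergodic or hyperbolic. This leaves the following problem.

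\begin{question}\label{q}
Does every closed connected real-analytic manifold of dimension at least three carry an analytic volume-preserving hyperbolic Bernoulli diffeomorphism?
\end{question}

It is the hyperbolic case of the problem of ``phase space dependence'' in the analytic category, discussed by Fayad and Katok \cite{FK14}. Flows cannot answer it, since the time maps of a flow have a zero exponent. We prove that the answer is positive.

\begin{theo}\label{main}
Let $M$ be a closed connected real-analytic manifold of dimension $d\ge3$, orientable or not, endowed with an analytic volume. Then $M$ has an analytic volume-preserving diffeomorphism, isotopic to the identity, which is Bernoulli and has one positive and $d-1$ negative Lyapunov exponents almost everywhere.
\end{theo}

Together with Katok's closing lemma \cite{Ka80}, this gives:

\begin{coro}
Every such manifold carries a topologically mixing, volume-preserving analytic diffeomorphism whose hyperbolic periodic points are dense.
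\end{coro}

Section \ref{s1} reviews earlier work and states the theorems we use. Section \ref{s2} reduces Theorem \ref{main} to three propositions, which are proved in Sections \ref{s3}--\ref{s7}.

\section{Results and techniques around the analytic realization problem}\label{s1}

\subsection{Smooth examples}
Anosov \cite{An74} built smooth ergodic flows on all closed manifolds of dimension at least three, and Brin, Feldman and Katok \cite{BFK81} built Bernoulli diffeomorphisms on them. Brin \cite{Br81} obtained examples with all exponents but one different from zero. The last zero exponent was removed two decades later in \cite{DP02}, by developing a perturbation of Shub and Wilkinson \cite{SW00} for partially hyperbolic maps. The version for flows is in \cite{HPT04}.

\subsection{Analytic examples}
Analytic Bernoulli maps of surfaces were found by Gerber \cite{Ge85} and by Lewowicz and Lima de S\'a \cite{LL86}. Berger \cite{Be23} used analytic surgeries to place a stochastic island on any symplectic surface. In higher dimension one has the algebraic examples and the stably ergodic ones, such as that of \cite{SW00}. Ergodic analytic maps of elliptic type are constructed on odd-dimensional spheres in \cite{FK14} and on the cylinder in \cite{Be24}. In dimension $d\ge 3$, all these works concern special manifolds.

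\subsection{Relative robustness}
Berger and Turaev \cite{BT19} needed positive metric entropy in a class of maps which can only approximate a given model. They obtained a model by surgery from a hyperbolic system, and showed that its chaotic behaviour survives all perturbations that keep certain heteroclinic links. They then used a free functional parameter to keep these links exactly. An ancestor of this idea is Gerber's conditional stability \cite{Ge85}.

We adopt this strategy, although we use no statement from \cite{BT19}. The structure we keep is a foliation, obtained by surgery from a variant of Hirsch's foliation \cite{Hi75}. Its holonomy contains the doubling map of the circle. A map which moves points forward along the leaves therefore has a positive exponent, however it distorts the leaves. The vector fields that preserve this structure depend linearly on a free differential form, which can be approximated by analytic ones.

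The freedom inside the leaves lets us equalize the other $d-1$ exponents, whose sum is negative. For this we rotate Oseledets directions in a high tower, an idea of Ma\~n\'e developed by Bochi and Viana \cite{BV05}; see \cite{AB03} for large rotations on small sets.

\subsection{Maps to surfaces}
The topology of $M$ enters through a map to an annulus with indefinite singularities and connected fibres. For oriented manifolds such maps were constructed by Gay and Kirby \cite{GK15}, whose method we adapt. We obtain a flow from this map by Thurston's patching argument \cite{Th76}, in the form given to it for maps with folds in \cite{ADK05}.

A Morse function is \emph{ordered} if critical points of lower index have lower values. A \emph{generic path} of functions consists of Morse functions with distinct critical values, except at finitely many times. At each of these there is a single birth, death or transverse crossing of two critical values.

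\begin{thm}[Cerf; see \cite{La14}]\label{cerf}
On a closed connected manifold of dimension at least three, consider two ordered Morse functions with distinct critical values, one local minimum and one local maximum. They are joined by a generic path of functions with one local minimum and one local maximum, which are ordered except at finitely many times.
\end{thm}

\begin{thm}[\cite{Ro76,GPS20}]\label{book}
Every closed connected $3$-manifold has an open book decomposition whose page is a sphere with holes or a projective plane with holes.
\end{thm}

\subsection{Pesin theory}
Let $f$ be a smooth volume-preserving diffeomorphism. We use the following facts from \cite{Pe77}.

Almost every $x$ has stable and unstable manifolds $W^s(x)$ and $W^u(x)$, tangent to the sums of the negative and of the positive Oseledets spaces. They are absolutely continuous: if the local unstable manifolds through a positive volume subset of a Pesin block all cross a disc of complementary dimension transversally, they meet it in a set of positive measure. The set where no exponent vanishes is a countable union, mod $0$, of ergodic components of positive volume. If $f$ is hyperbolic and all its iterates are ergodic, it is Bernoulli.

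For a hyperbolic periodic orbit $p$, let $\Lambda^u(p)$ be the set of $x$ such that $W^u(x)$ meets $W^s(p)$ transversally at some point. Define $\Lambda^s(p)$ symmetrically.

\begin{thm}[\cite{HHTU11}]\label{hhtu}
If $\Lambda^s(p)$ and $\Lambda^u(p)$ have positive volume, they coincide mod $0$, and $f$ is ergodic and hyperbolic on this set. Every hyperbolic ergodic component arises in this way from some $p$.
\end{thm}

\subsection{Analytic tools}\label{analytic}
By the theorems of Whitney, Morrey and Grauert \cite{Gr58}, a closed smooth manifold has an analytic structure, unique up to analytic diffeomorphism. Analytic maps, and analytic sections of analytic bundles, are $C^\infty$-dense. By Cartan \cite{Ca57}, the sheaf of analytic functions has trivial $H^1$, and a closed analytic submanifold is the zero set of an analytic function.

Elliptic regularity for an analytic metric has two consequences. First, a closed form with values in a flat bundle is a $C^\infty$-limit of analytic closed forms in its class: the harmonic part is analytic, and one approximates a primitive of the rest. Second, two analytic volumes of equal mass differ by an analytic diffeomorphism: in Moser's argument \cite{Mo65}, one takes the vector field from a solution of Poisson's equation.

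\medskip\noindent\textbf{Conventions.} We put $\T=\R/\Z$ and $n=d-1$. The forms denoted by $\beta,\gamma,\zeta,\xi,\alpha$ take values in the orientation bundle. They can thus be integrated over co-oriented submanifolds.

\section{Proof of the main theorem}\label{s2}

In Sections \ref{s3}--\ref{s5} we construct an analytic manifold diffeomorphic to $M$, still denoted by $M$, together with:
\begin{itemize}
\item an analytic volume $\mu$ and a closed analytic submanifold $Z$ of codimension two;
\item an analytic $1$-form $\omega$ with $\omega\wedge d\omega=0$, whose zero set consists of $Z$ and finitely many points;
\item a time map $\varphi$ of an analytic $\mu$-preserving flow tangent to $\ker\omega$.
\end{itemize}
Let $\cF$ be the foliation defined by $\omega$ on $M_*=\{\omega\ne0\}$, and let $\vol$ be $\mu$ normalized to mass one. Given a $(d-3)$-form $\xi$ which vanishes to second order on $Z$, define the vector field $Y_\xi$ by
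\begin{equation}\label{Y}
i_{Y_\xi}\mu=d(\omega\wedge\xi).
\end{equation}
It preserves $\mu$. It is tangent to $\cF$ because $\omega\wedge d(\omega\wedge\xi)=0$. We consider maps of the form
\begin{equation}\label{f}
f=g\circ\varphi,\qquad g=\exp Y_{\xi_r}\circ\dots\circ\exp Y_{\xi_1}.
\end{equation}
Among them, Definition \ref{adm} singles out the \emph{admissible} maps. Each of these has a distinguished hyperbolic fixed point $p$.

\begin{prop}\label{Pu}
For every admissible map, $\Lambda^u(p)$ has full volume.
\end{prop}

\begin{prop}\label{Pa}
An admissible map whose forms $\xi_i$ have compact support in $M_*$ is a $C^1$-limit of analytic admissible maps.
\end{prop}

These two statements are proved in Section \ref{s6}, and the next one in Section \ref{s7}.

\begin{prop}\label{Ps}
There is an admissible map $f_*$, whose forms $\xi_i$ have compact support in $M_*$, with the following property. For every admissible $f$ which is $C^1$-close to $f_*$, the set $\Lambda^s(p)$ contains a set of positive volume on which $d-1$ exponents are negative.
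\end{prop}

\noindent\textbf{Proof of Theorem \ref{main}.}
By Proposition \ref{Pa}, there is an analytic admissible map $f$ to which Proposition \ref{Ps} applies. Then $\Lambda^s(p)$ has positive volume, and $\Lambda^u(p)$ has full volume by Proposition \ref{Pu}. Since $p$ is fixed, these sets do not change when $f$ is replaced by an iterate. By Theorem \ref{hhtu}, every iterate of $f$ is ergodic and hyperbolic, so $f$ is Bernoulli. It has $d-1$ negative exponents, and the last one is positive because their total sum is zero. By \eqref{f}, $f$ is isotopic to the identity. Finally, by Section \ref{analytic}, an analytic conjugacy carries $f$ to the given analytic manifold and $\mu$ to a multiple of the given volume. \qed

\section{A foliation with expanding holonomy}\label{s3}

Put $\Sigma=\T\times S^{d-2}$, with first coordinate $s$.

\begin{prop}\label{top}
There exist a compact $d$-manifold $W$ with two boundary components $\partial_\pm W$, each identified with $\Sigma$, a smooth map $G=(u,\tau):W\to\T\times[0,1]$, and a closed $(d-2)$-form $\zeta$ on $W$, with the following properties.
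\begin{itemize}
\item[$(W_1)$] We have $\partial_-W=\{\tau=0\}$ and $\partial_+W=\{\tau=1\}$, with
\[u=2s\ \text{ on }\partial_-W,\qquad u=s\ \text{ on }\partial_+W.\]
The level $\{u=0\}$ is a sphere with three holes or, for $d=3$, possibly a projective plane with three holes.
\item[$(W_2)$] The critical set $\cC$ of $G$ is a compact curve in the interior of $W$, which meets each level of $u$ in a finite set. Near each point of $\cC$ there are coordinates $(u,x)$ or $(\tau,x)$, $x\in\R^n$, in which, up to additive constants, one of the following holds:
\begin{align*}
&\tau=a(u)+Q(x)&&\text{(fold)},\\
&\tau=a(u)+x_1^3\pm ux_1+Q(x_2,\dots,x_n)&&\text{(cusp)},\\
&u=\pm\tau^2+Q(x)&&\text{(Morse point)}.
\end{align*}
Here $Q$ is a sum of squares with both signs. Only folds occur on $\{u=0\}$.
\item[$(W_3)$] Near each fibre of $G$, the form $\zeta$ is cohomologous to a form which vanishes near the critical points of the fibre and has positive integral on each component of the fibre minus these points. Fibres are co-oriented by $du\wedge d\tau$. Moreover $[\zeta|_{\partial_+W}]=2[\zeta|_{\partial_-W}]$ on $\Sigma$.
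\item[$(W_4)$] Let $\widehat M$ be obtained from $W$ by identifying its boundary components. Then $M$ is obtained from $\widehat M$ by surgery along finitely many disjoint framed circles, transverse to the levels of $u$.
\end{itemize}
\end{prop}

We first build a closed manifold $N$ with a map $(u,\tau):N\to\T\times\R$. On each level of $u$, the function $\tau$ will have one local minimum, one local maximum and connected regular levels. The extrema will trace two homologous circles $c_-,c_+$ with trivial normal bundles, and all other singularities will be as in $(W_2)$.

\subsection{The manifold $N$ when $d\ge4$}
Call a Morse function \emph{simple} if it has distinct critical values, one local minimum, one local maximum and connected levels.

In dimension $k\ge3$, an ordered function with one local minimum and one local maximum has connected levels. Indeed, passing a critical point of index between $1$ and $k-2$ does not disconnect a level, and the remaining levels are reached from the top by passing points of index $1$. In the same way, a compact connected $k$-manifold with connected boundary has a Morse function which is constant on the boundary and has a single interior extremum and connected levels.

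A simple function can be ordered by repeatedly exchanging two consecutive critical values that are in the wrong order \cite{Mi65}. After an exchange, the only new level is obtained from the connected level below it by passing a point of index at most $k-2$. So it is connected. By Theorem \ref{cerf}, we obtain:
\begin{itemize}
\item[$(*)$] In dimension at least three, any two simple functions are joined by a generic path of functions with one local minimum, one local maximum and connected regular levels.
\end{itemize}

Take an ordered simple function on $M$. Remove small round balls around its extrema, and identify the two boundary spheres by the identity or by a reflection. We get a manifold $N$, the result of a $0$-surgery on $M$, and a Morse map $u:N\to\T$ with connected levels and no extrema. We let $\{u=0\}$ be the glued sphere. Near it, let $\tau$ be a height function invariant under the reflection.

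\emph{Singular levels.} Near a critical point $x_0$, write $\pm(u-u(x_0))=-|x'|^2+|x''|^2$, choosing the sign so that $\dim x''\ge2$. Let $L$ be a nearby level on which this expression is negative. It contains the sphere $S=\{x''=0\}$, with normal coordinates $x''$. There is a diffeomorphism from $L\setminus S$ onto the singular level minus $x_0$ which preserves $x''$ near $S$.

Take a small ball in the $x''$-space whose boundary is $\{x_1''=0\}$ near $0$, and consider its product with $S$ in $L$. If $S$ consists of two points, join the two balls by a tube. The boundary $H$ of this domain divides $L$ into two connected parts, and $H\setminus S$ is connected. Applying the remark on manifolds with boundary to both parts, we get a simple function on $L$ which has $H$ as a regular level and equals $x_1''$ near $S$.

Transfer this function to the singular level, and extend it to a neighbourhood in $N$ so that $\tau=x_1''$ near $x_0$. Then $x_0$ is a Morse point as in $(W_2)$. The regular fibres of $(u,\tau)$ near the fibre of $x_0$ are $H$ and its surgery along $S$, and both are connected. So $\tau$ is simple on the nearby regular levels.

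\emph{Regular levels.} We extend $\tau$ to the rest of $N$ by $(*)$.

\emph{The classes of $c_\pm$.} Each of $c_\pm$ crosses $\{u=0\}$ once. Hence $c_+-c_-$ is homologous to an embedded loop $\ell$ in the regular level just above the critical points of index $1$. On this level take a simple function which is $|y|^2-\varepsilon\chi(|y|)\cos t$ on a tubular neighbourhood of $\ell$, and is larger outside. Here $t$ is the angle along $\ell$, $y$ is the normal coordinate, $\chi$ is a cut-off and $\varepsilon$ is small. Replacing $t$ by $t-t_0$, $t_0\in[0,2\pi]$, gives a loop of simple functions whose minimum runs along $\ell$ and whose maximum is fixed.

Insert this loop in the family $\tau$, reaching it by a path from $(*)$ and returning by the same path. Now $c_-$ and $c_+$ are homologous. One of the two gluings along $\{u=0\}$ makes their normal bundles trivial, and we choose that one.

\subsection{The manifold $N$ when $d=3$}
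Cap off the pages of the open book of Theorem \ref{book}. We obtain a bundle $u:N\to\T$ with fibre $S^2$ or $\R P^2$, and disjoint framed sections $K_0,\dots,K_r$, surgery along which gives $M$.

Choose any fibred trivialization $\T\times D^2$ of a thin tube around $K_0$. It extends to a trivialization of $N$, because the disc and the M\"obius band have trivial mapping class groups relative to the boundary \cite{Ep66}. Let $\tau$ be independent of $u$, with one minimum and one maximum, both in $D^2$, and with one saddle in the case of $\R P^2$. The circles $c_\pm$ are then parallel copies of $K_0$.

\subsection{Inserting the Hirsch block}
We may assume that the extreme values of $\tau$ do not depend on $u$, and that $\tau=|y|^2$ on a tube $\T\times B^n$ around $c_-$. Let $R_\theta$ be the rotation of angle $\theta$ in the first two coordinates of $B^n$. Take an $R_\pi$-invariant Morse function $\tau_0$ on $B^n$, equal to $|y|^2$ near the boundary, with two minima exchanged by $R_\pi$ and one further critical point, of index $1$. In the tube, replace $\tau$ by $\tau_0(R_{-\pi u}y)$. The minima now trace a single circle $c_2$, which covers $\T$ twice.

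Remove from $N$ thin tubes around $c_2$ and $c_+$ bounded by levels of $\tau$. This defines $W$. After rescaling $\tau$, properties $(W_1)$ and $(W_2)$ hold. The identifications of $\partial_\pm W$ with $\Sigma$ are given by framings of $c_+$ and $c_2$, chosen below.

\begin{proof}[Proof of $(W_3)$]
An integral $2$-chain in $N$ with boundary $2c_+-c_2$ defines a class in $H_2(W,\partial W)$. Let $\zeta$ represent its Poincar\'e--Lefschetz dual, with the sign for which the integral over every regular fibre is $2$. Below the saddle of $\tau_0$, a fibre has two components. They are exchanged by the monodromy, so each has integral $1$. The same holds for the two lobes of the fibre through that saddle. All other regular fibres are connected.

If $d\ge4$, the other singular fibres remain connected after their critical points are removed. For a Morse point we get $H\setminus S$. A fibre through a cusp is homeomorphic to a regular fibre, of dimension at least two. A fibre through one or two folds, once punctured, is a nearby regular fibre minus the vanishing spheres. Crossings are transverse, so we can take this regular fibre on the side of each fold where the vanishing sphere has codimension at least two.

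If $d=3$, the only remaining case is the fibre through the saddle in $\R P^2$. It consists of two one-sided loops. Start with a representative of $[\zeta]$ which vanishes near the saddle, and add $d\alpha$, where $\alpha$ is locally constant near the saddle. Since $\alpha$ has values in the orientation bundle, the integrals over the loops change by $2\alpha$ and $-2\alpha$. So we can make both equal to $1$.

For $d\ge4$, a class of degree $d-2$ on $\Sigma$ is determined by its integral on the sphere, and the last assertion of $(W_3)$ follows. For $d=3$, take as $2$-chain twice the product annulus between $c_+$ and $c_-$, plus a chain in the tube around $c_-$. It meets $\partial_+W$ in twice a longitude and $\partial_-W$ in the class of a longitude. We use these longitudes as framings, and the assertion follows again.
\end{proof}

\begin{proof}[Proof of $(W_4)$]
Take an arc $\sigma$ in $\{u=0\}$ joining a point $(0,b)\in\partial_-W$ to $(0,b)\in\partial_+W$. It closes up to a circle $C\subset\widehat M$. After composing one framing with a reflection if necessary, $C$ has trivial normal bundle. Frame it with first vector transverse to the levels of $u$.

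The manifold $\widehat M$ is obtained from $N$ by attaching a round $1$-handle along $c_+$ and $c_2$. This round handle is the union of a $1$-handle, located at $s=0$, and of a $2$-handle which passes twice over it. The $2$-handle attached along $C$ cancels the $1$-handle. After the two corresponding slides, the other $2$-handle is attached along the band sum $c$ of $c_+$ and $c_2$, the band being the product of $\sigma$ with a short $u$-interval. Thus surgery on $\widehat M$ along $C$ gives the same manifold as a surgery on $N$ along $c$. The band removes two of the three intersections of $c_+\cup c_2$ with $\{u=0\}$, so $c$ crosses this level exactly once.

If $d\ge4$, that level is the belt sphere of the $0$-surgery which produced $N$. By handle cancellation, surgery along $c$ gives $M$, whatever its framing.

If $d=3$, take for $\sigma$ a straight segment in $D^2$ from $c_+$ to the nearer strand of $c_2$. Cut along $\{u=0\}$, the curve $c$ is an arc in $[0,1]\times D^2$ with a diagram having one crossing. So $c$ is isotopic to $K_0$ in the tube $\T\times D^2$. Its framing differs from that of the chosen trivialization by a fixed integer. The trivialization was arbitrary, so we choose it to give $c$ the framing of $K_0$. Then surgery along $C,K_1,\dots,K_r$ gives $M$.

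Finally, push $\sigma$ so that it starts and ends at $s=\varepsilon$, with $u$ decreasing along it from $2\varepsilon$ to $\varepsilon$. This isotopy makes $C$ transverse to the levels of $u$.
\end{proof}

\section{A volume-preserving flow along the leaves}\label{s4}

We give $\widehat M$ its smooth structure by collars on which $u$ does not depend on $\tau$, and regard $\Sigma$ as a hypersurface of $\widehat M$. Let $E$ be the flat line bundle on $\widehat M$ whose sections are the functions $h$ on $W$ with $h|_{\partial_-W}=2h|_{\partial_+W}$. Then $du$ is a closed $E$-valued form. If $\gamma$ is a closed $E^*$-valued $(d-2)$-form and $\mu_0$ is a volume, the equation
\[i_{X_0}\mu_0=-du\wedge\gamma\]
defines a volume-preserving vector field on $\widehat M$, tangent to the levels of $u$. It satisfies $d\tau(X_0)\,\mu_0=du\wedge d\tau\wedge\gamma$.

Put $F_s=\{s\}\times S^{d-2}\subset\Sigma$. An orbit which enters $W$ through $F_s$ can only leave through $F_{2s}$. Denote the partially defined passage maps from $F_0$ and from $F_{1/2}$ to $F_0$ by $P$ and $P^*$.

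\subsection{Construction of the flow}

\begin{prop}\label{flow}
The form $\gamma$ can be chosen so that:
\begin{itemize}
\item[$(X_1)$] $d\tau(X_0)>0$ off $\cC$ and $X_0=0$ on $\cC$. At each point of $\cC$, the linearization of $X_0$ has an eigenvalue with positive real part and one with negative real part.
\item[$(X_2)$] There are closed balls $D\subset F_0$ and $D^*\subset F_{1/2}$, in the domains of $P$ and $P^*$, such that the interiors of $D$ and $P^*(D^*)$ cover $F_0$. In suitable coordinates, $P$ is a contraction of $D$ into its interior.
\end{itemize}
\end{prop}

\begin{proof}
Call a closed form $\gamma$ \emph{positive} if $du\wedge\gamma$ vanishes on $\cC$ and, locally,
\[du\wedge d\tau\wedge\gamma\ge c\,\dist(\cdot,\cC)^2\mu_0\quad\text{for some }c>0.\]

\emph{Step 1: local models.} At a fold, let $v$ be a diagonal linear vector field in $x$, with trace zero, whose coefficients have the signs of those of $Q$. It exists because $Q$ has both signs. One of the forms $\pm i_vdx$ is positive.

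At a cusp, let $v$ be the sum of $(3x_1^2\pm u)\partial_{x_1}$ and of a diagonal field in $x_2,\dots,x_n$ with the signs of $Q$ and trace $-6x_1$. For each $u$ the form $i_vdx$ is closed. Up to sign, the total differential of a smooth family of primitives is positive.

At a Morse point, number the coordinates so that $x_1^2$ and $x_2^2$ have opposite signs in $Q$. With $v$ as for a fold, take
\[\pm i_vdx+d\tau\wedge dx_3\wedge\dots\wedge dx_n .\]
This form is positive, and the linear part of the associated vector field is a saddle in the $(x_1,x_2)$-plane.

\emph{Step 2: near a fibre.} Take the representative of $[\zeta]$ given by $(W_3)$. On each component of the punctured fibre, it is a compactly supported density with positive integral. By adding an exact form, we make this density non-negative, and positive outside small neighbourhoods of the critical points, while the form still vanishes near these points.

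Now add $\varepsilon\,d(\chi\alpha)$ at each critical point, where $d\alpha$ is the local model and the cut-off $\chi$ equals $1$ on a slightly larger neighbourhood. For small $\varepsilon$, the result is positive near the fibre.

\emph{Step 3: patching.} We have positive forms $\zeta+d\alpha_i$ over the sets of a finite open cover of $\T\times[0,1]$. Let $(\rho_i)$ be a subordinate partition of unity, such that one function equals $1$ near the image of each cusp and each Morse point. Put
\[\gamma=\zeta+d\Big(\sum_i(\rho_i\circ G)\,\alpha_i\Big).\]
The form $du\wedge d(\rho_i\circ G)$ is a multiple of $du\wedge d\tau$. It vanishes on $\cC$, and its product with $d\tau$ is zero. Hence $\gamma$ is positive.

\emph{Step 4: wide channels.} On the level $L_0=\{u=0\}$, almost every orbit crosses $W$. Choose a flow tube across $L_0$ over a closed ball $D\subset F_0$, and another over $D^*\subset F_{1/2}$. Multiply $\gamma|_{L_0}$ by a non-negative function supported in the tubes and constant on orbits. We get a closed form $\gamma_1$, which we normalize to have the same integrals as $\gamma$ on the two components of $L_0\cap\partial_-W$. By $(W_1)$ and duality, these integrals determine a class of degree $d-2$ on $L_0$. So $\gamma_1$ is cohomologous to $\gamma|_{L_0}$.

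Pull $\gamma_1$ back to a product neighbourhood of $L_0$. Then $\frac15\gamma+\frac45\gamma_1$ is positive near $L_0$, and we patch it with $\gamma$ as in Step 3. The orbits in $L_0$ are unchanged, but now $D$ and $D^*$ carry more than $3/4$ of the flux through $F_0$ and $F_{1/2}$.

\emph{Step 5: gluing.} By the last assertion of $(W_3)$, the same patching, with a function of $\tau$, makes $\gamma$ near $\partial_+W$ match $2\gamma$ near $\partial_-W$. Thus $\gamma$ becomes a positive closed $E^*$-valued form on $\widehat M$.

This gives $(X_1)$. At cusps and Morse points the eigenvalues are read from the local models. At a fold, the derivative of the indefinite form $Q$ along the linearized field in the level is positive definite, so Lyapunov's inertia theorem applies.

\emph{Step 6: the return map.} Normalize the flux volume on each $F_s$ to one. The maps $P$ and $P^*$ halve volumes and have disjoint images. The closure $D'$ of $F_0\setminus P^*(D^*)$ is a ball of volume less than $5/8$, and it contains $P(D)$.

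We may add to $\gamma$ a form $d\tau\wedge\alpha_\tau$ supported in the interior of the collar of $\partial_+W$, where the $\alpha_\tau$ are closed $(d-3)$-forms on $S^{d-2}$. This keeps $\gamma$ closed and positive. It composes $P$ and $P^*$ with the end map of an arbitrary volume-preserving isotopy of $F_0$.

Since $D$ has volume greater than $3/4$, some such isotopy moves $D'$ into the interior of $D$. For $d=3$ it is a rotation, and $P|_D$ is then affine with slope $\pm1/2$. For $d\ge4$ it is given by the disc theorem and Moser's argument. These also give a further isotopy, supported in $D$, which makes $P|_D$ a linear similarity in volume-preserving coordinates. This proves $(X_2)$.
\end{proof}

The fixed point of $P$ lies on a hyperbolic closed orbit $\cO$, with one multiplier equal to $2$ and $d-2$ contracting multipliers. We scale $\mu_0$ so that its period is $1$, and write $\varphi_0^t$ for the flow of $X_0$. After a small isotopy, the circles in $(W_4)$ miss $\cC\cup\cO$.

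\subsection{What survives a perturbation}

\begin{lemm}\label{local}
There are arbitrarily small compact neighbourhoods $U\subset U_1$ of $\cC$ and $V$ of $\cO$, and $\varepsilon_1>0$, such that:
\begin{enumerate}
\item If $F:U_1\to\widehat M$ is at $C^1$-distance less than $\varepsilon_1$ from $\varphi_0^1$, the two-sided $F$-orbits in $U$ along which $u$ varies by less than $\varepsilon_1$ lie in finitely many Lipschitz submanifolds of codimension at least two.
\item If $F$ is at $C^1$-distance less than $\varepsilon_1$ from $\varphi_0^1$ near $V$, its maximal invariant set in $V$ is a normally hyperbolic circle in the interior of $V$, with one expanding and $d-2$ contracting normal directions.
\end{enumerate}
\end{lemm}

\begin{proof}
The second statement is the persistence of normally hyperbolic manifolds \cite{HPS77}.

For the first, take around $z\in\cC$ a coordinate ball so small that $F$ is Lipschitz-close to $D\varphi_0^1(z)$ on it. The difference of two two-sided orbits in this ball stays in a cone around the centre space, since otherwise it would grow exponentially in one direction of time. So these orbits lie in a Lipschitz graph over the centre space. By $(X_1)$, this space has codimension at least two.

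Each level of $u$ contains finitely many points of $\cC$, and we take their balls disjoint. By compactness, finitely many levels suffice, with the following property when $U$ and $\varepsilon_1$ are small. The points of $U$ in any $u$-interval of length $\varepsilon_1$ lie in much smaller concentric balls of one of these families. An orbit in $U$ then cannot pass from one ball to another.
\end{proof}

We fix such $U_1$ and $V$, disjoint from each other, and so small that their orbits for time at most $2$ miss the surgery circles.

An \emph{$\varepsilon$-trajectory} is a piecewise continuous curve $c:[0,\infty)\to\widehat M$ such that
\[\dist\big(c(t+t'),\varphi_0^{t'}c(t)\big)<\varepsilon\qquad\text{for all }t\ge0,\ t'\in[0,1].\]

\begin{lemm}\label{pseudo}
There is $\varepsilon_2>0$ such that every $\varepsilon_2$-trajectory $c$ satisfies:
\begin{enumerate}
\item If $c$ stays in $W$, $u$ varies by less than $\varepsilon_2$ along it, and $c(t)$ accumulates on $c(0)$ as $t\to\infty$, then $c(0)\in U$.
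\item If $c$ traverses $W$ infinitely many times, always crossing $\Sigma$ within $\varepsilon_2$ of $F_0$, then $c(t)\in V$ for all large $t$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that the first statement fails for all $\varepsilon_2$. A Hausdorff limit of the corresponding periodic chains is an invariant chain transitive set, contained in one level of $u$ in $W$ and not contained in $\cC$. On this level, $\tau$ is a strict Lyapunov function with finitely many rest points. Hence every chain transitive set is a rest point \cite{Co78}, a contradiction.

For the second statement, cover $F_0$ by two compact sets lying in the interiors of $D$ and of $P^*(D^*)$. Suppose that a late crossing is near the second set. Following $c$ backwards for a bounded time, we find that the previous crossing is near $F_{1/2}$, which is excluded. So all late crossings are near the first set. They are then separated by bounded times, and follow a pseudo-orbit of the contraction $P|_D$ whose errors tend to zero with $\varepsilon_2$.
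\end{proof}

\section{Analytic surgery}\label{s5}

Give $\widehat M$ an analytic structure. By Section \ref{analytic}, we can approximate $du$ and $\gamma$ by cohomologous analytic closed forms with values in $E$ and $E^*$. The first has the form $d\bar u$, where $\bar u-u$ is a small section of $E$. Thus $\bar u:W\to\T$ is a Morse map, and it satisfies \emph{exactly}
\begin{equation}\label{double}
\bar u|_{\partial_-W}=2\,\bar u|_{\partial_+W}.
\end{equation}
Call the second form $\bar\gamma$. Then $\beta=-d\bar u\wedge\bar\gamma$ is an analytic closed $(d-1)$-form. Define $\bar X$ by $i_{\bar X}\mu_0=\beta$. This vector field is as close to $X_0$ as we wish.

Approximate each circle $K$ of $(W_4)$ by an analytic one. It is transverse to the levels of $\bar u$, while $\bar X$ is tangent to them and does not vanish on $K$. Hence near $K$ there are analytic coordinates $(\theta,y)\in\R/2\pi\Z\times\R^n$ in which $d\bar u$ is a positive multiple of $d\theta$ and
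\[\beta=d\theta\wedge dy_1\wedge\dots\wedge dy_{n-1}.\]
To get them, extend a parameter $\theta$ of $K$ constantly along the local levels. Take coordinates $(\theta,y_1,\dots,y_{n-1})$ on an analytic hypersurface through $K$ transverse to $\bar X$, and extend them constantly along the orbits of $\bar X$. Then replace $y_1$ by the integral, with respect to $y_1$, of the density of $\beta$.

For $d\ge4$, these coordinates can be chosen to induce the prescribed framing of $K$, since $\pi_1(SO(n-1))\to\pi_1(SO(n))$ is onto. In that case we put $k=0$. For $d=3$, the two framings differ by some number $k\in\Z$ of turns.

Remove $K$, and glue in $\{z\in\C:|z|<\varepsilon\}\times S^{d-2}$ by the map
\begin{equation}\label{surg}
\theta=\arg z,\qquad y=|z|^4z_k\,b\qquad(z\ne0,\ b\in S^{d-2}).
\end{equation}
Here $z_k=z^k$ for $k\ge0$ and $z_k=\bar z^{-k}$ for $k<0$; when $d=3$ we regard $y$ and $b$ as complex numbers. The map \eqref{surg} is an analytic diffeomorphism onto a punctured tube, and the gluing is the required surgery.

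Doing this for all the circles, we obtain an analytic manifold diffeomorphic to $M$, which we denote by $M$ from now on. Let $Z$ be the union of the spheres $\{z=0\}$. We regard $M\setminus Z$ as an open subset of $\widehat M$. By \eqref{surg}, this inclusion is Lipschitz along the levels of $\bar u$.

The form $|z|^2d\theta$ is analytic, and $dy_1$ is divisible by $|z|^2$. So $\beta$ extends analytically to $M$.

The local forms $d\bar u$ off $Z$, and $|z|^2d\theta$ near $Z$, differ on overlaps by positive analytic factors. By Cartan's theorem, they are positive multiples of one global analytic form $\omega$. It is integrable, and it vanishes exactly on $Z$ and at the critical points of $\bar u$.

Choose an analytic volume $\mu$ on $M$ which is $C^2$-close to $\mu_0$ outside thin neighbourhoods of the surgery circles. Define the analytic vector field $X$ by $i_X\mu=\beta$. Then
\[X=\rho\bar X\quad\text{on }M\setminus Z,\]
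where, by \eqref{surg}, $\rho$ is comparable to a positive power of $\dist(\cdot,Z)$.

The continuation of $\cO$, which we still call $\cO$, lies in $\{\bar u=0\}$ and has a period $T$ close to $1$. Let $\varphi$ be the time-$T$ map of $X$. It fixes $\cO$ pointwise.

We take all the approximations so close that three conditions hold. The map $\varphi$ satisfies the hypotheses of Lemma \ref{local}. The orbits of $\bar X$ are $\varepsilon_2/2$-trajectories. The difference $\bar u-u$ is much smaller than $\varepsilon_1$ and $\varepsilon_2$.

\section{Robustness relative to the foliation}\label{s6}

\subsection{Admissible maps}
Let $f=g\circ\varphi$ be as in \eqref{f}, and let $(g_t)$ be the isotopy from the identity to $g$ given by the successive flows. Denote by $\cT_U(f)$ and $\cT_V(f)$ the maximal invariant sets of $f$ in $U$ and in $V$, and by $\cT(f)$ their union. The small constant $\varepsilon_0$ in the next definition is fixed at the beginning of Section \ref{noescape}.

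\begin{defi}\label{adm}
The map $f$ is \emph{admissible} if:
\begin{itemize}
\item[$(A_1)$] For some $\varepsilon<\varepsilon_0$, the distance from $y$ to $g_t(y)$ along the leaf is at most $\varepsilon\rho(y)$, for all $y\in M_*$ and all $t$.
\item[$(A_2)$] Near $\cT_U(f)$, the map $f$ agrees with a map $F$ as in Lemma \ref{local}(1).
\item[$(A_3)$] The set $\cT_V(f)$ is a circle as in Lemma \ref{local}(2). The only periodic points on it are two hyperbolic fixed points $p$ and $q$, with $p$ attracting in the circle.
\end{itemize}
\end{defi}

The maximal invariant set in a compact set depends upper semicontinuously on the map. Together with a cut-off for $(A_2)$ and normal hyperbolicity for $(A_3)$, this gives:
\begin{itemize}
\item[$(\dagger)$] Fix a neighbourhood of $\cT(f)$. Conditions $(A_2)$ and $(A_3)$ persist under perturbations which are $C^0$-small on $M$ and $C^1$-small on this neighbourhood. If the perturbation vanishes there, then $\cT(f)$ does not change.
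\end{itemize}

An orbit which stays near $\cO$ in the future has $\bar u=0$, by \eqref{double}. So $W^s(p)$, which has dimension $n$, is an open subset of a leaf. Consequently $W^u(p)$ is a curve transverse to $\cF$.

\begin{lemm}\label{box}
A $\mu$-preserving vector field which is tangent to $\cF$ and compactly supported in a foliated box of $M_*$ equals $Y_\xi$, for some $\xi$ compactly supported in this box.
\end{lemm}

\begin{proof}
Write $i_Y\mu=d\bar u\wedge\gamma_{\bar u}$. Each $\gamma_{\bar u}$ is a closed compactly supported $(n-1)$-form on $\R^n$. Since $H_c^{n-1}(\R^n)=0$, these forms have a smooth family of compactly supported primitives. It remains to note that $\omega$ is a non-vanishing multiple of $d\bar u$.
\end{proof}

Any vector field on the circle $\cO$ extends to a sum of such fields. Indeed, take a foliated box in which $\mu$ is standard and $\cO$ is the $x_1$-axis. There we can use the Hamiltonian field, in the $(x_1,x_2)$-planes, of a cut-off of $x_2a(x_1)$.

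Let $Y$ be such an extension of a field on $\cO$ with two nondegenerate zeros. For small $\varepsilon>0$, the map
\begin{equation}\label{f0}
f_0=\exp(\varepsilon Y)\circ\varphi
\end{equation}
is admissible.

\begin{proof}[Proof of Proposition \ref{Pa}]
Let $h\ge0$ be an analytic function with zero set $Z$. Fix $j$ so large that $h^j$ and its differential are $O(\rho)$. Approximate the smooth forms $h^{-j}\xi_i$ by analytic forms $\xi_i'$, and replace $\xi_i$ by $h^j\xi_i'$ in \eqref{f}. The new map is analytic and $C^1$-close to the old one.

Near the zeros of $\omega$, the old vector fields vanish and the new ones are at most a small multiple of $\rho$. Away from these zeros, $(A_1)$ is an open condition. So $(A_1)$ persists, and $(A_2)$, $(A_3)$ persist by $(\dagger)$.
\end{proof}

\subsection{A positive exponent}\label{noescape}
Let $f$ be admissible and $x\in M_*$. The arc from $x$ to $\varphi(x)$ is an orbit arc of $\bar X$, whose duration is comparable to $\rho(\varphi(x))$. By $(A_1)$, the jump from $\varphi(x)$ to $f(x)$, measured in $\widehat M$, is at most a constant times $\varepsilon_0$ times this duration. We fix $\varepsilon_0$ so small that the following two statements hold.

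First, by Gronwall's inequality, the arcs along a forward $f$-orbit form an $\varepsilon_2$-trajectory whenever their total duration is infinite.

Second, let $\nu(x)$ be the algebraic number of times that the path from $x$ to $f(x)$, along the flow and then along $(g_t)$, crosses $\Sigma$. Then $\nu(x)\ge0$. Indeed, $\bar X$ is transverse to $\Sigma$, so the jump can only undo a crossing which the flow has just made.

By \eqref{double},
\begin{equation}\label{factor}
\bar u\circ f=2^{\nu}\,\bar u .
\end{equation}

\begin{lemm}\label{escape}
In each level of $\bar u$, the set of $x$ such that $\nu(f^jx)=0$ for all $j\ge0$ has zero $n$-dimensional measure.
\end{lemm}

\begin{proof}
The map $f$ sends this set into itself, and preserves on it the measure obtained by dividing $\mu$ by $d\bar u$. This measure is finite. Its density is bounded near $Z$, and is integrable near a nondegenerate critical point because $d\ge3$.

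So almost every point of the set is recurrent and has its whole two-sided orbit in the set. By Lemma \ref{pseudo}(1), this orbit lies in $U$. By $(A_2)$ and Lemma \ref{local}(1), such orbits lie in a set of dimension at most $n-1$.
\end{proof}

By Fubini's theorem and Lemma \ref{escape}, the Birkhoff average $\bar\nu$ of $\nu$ is positive almost everywhere. By \eqref{factor} and recurrence, the exponent of $Df$ on the line $TM/T\cF$ equals $\bar\nu\log2$. Since $f$ preserves the volume, we get:
\begin{equation}\label{sum}
\text{the $n$ exponents of $Df|_{T\cF}$ have sum $-\bar\nu\log2<0$ almost everywhere.}
\end{equation}

\subsection{Proof of Proposition \ref{Pu}}
Consider a level on which $\bar u$ is a dyadic rational. By Lemma \ref{escape}, almost every point $y$ of this level has an orbit which crosses $\Sigma$ infinitely often. By \eqref{factor}, this orbit eventually lies in $\{\bar u=0\}$. By Lemma \ref{pseudo}(2), it eventually stays in $V$. So $y\in W^s(p)\cup W^s(q)$ by $(A_3)$. As $W^s(q)$ has dimension $n-1$, we conclude that \emph{$W^s(p)$ has full measure in every dyadic level}.

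Let $A$ be any set of positive volume. Since $TM/T\cF$ has a positive exponent, $W^u(x)$ is transverse to $\cF$ at $x$ for almost every $x$. Take such a point $x\in M_*$ which is also a density point of the intersection of $A$ with a Pesin block.

Dyadic rationals are dense, so the local unstable manifold of $x$ crosses a plaque of a dyadic level transversally. By Fubini's theorem, this plaque contains a disc $\Delta$ of complementary dimension, crossing that manifold transversally, in which $W^s(p)$ has full measure.

By absolute continuity, the local unstable manifolds of the nearby points of $A$ in the block meet $\Delta$ in a set of positive measure. So one of them meets $W^s(p)$, and it does so transversally. Thus $\Lambda^u(p)$ meets every set of positive volume. \qed

\section{Contraction along the leaves}\label{s7}

We prove Proposition \ref{Ps} by two perturbations of the map $f_0$ in \eqref{f0}. The first makes all exponents along $\cF$ negative on a large set. The second connects this set to $p$.

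\subsection{Equalizing the exponents}
Let $\chi_f$ denote the largest exponent of $Df|_{T\cF}$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the exponents of $Df_0|_{T\cF}$, and let $m$ be their mean. By \eqref{sum}, $m<0$ almost everywhere.

\begin{lemm}\label{tower}
Let $\cN\supset M\setminus M_*$ be a compact null set, and let $\kappa>0$. There are a compact set disjoint from $\cN$, and forms $\xi$ supported in it with $Y_\xi$ arbitrarily $C^0$-small, such that $f_1=\exp Y_\xi\circ f_0$ satisfies
\[\int_A\chi_{f_1}\,d\vol\le\int_Am\,d\vol+\kappa\qquad\text{for every $f_1$-invariant set }A.\]
\end{lemm}

\begin{proof}
In this proof, all implicit constants depend only on $f_0$. Fix a small $\vartheta>0$. For $1\le j\le n$, let $A_j(x)$ be the restriction of $Df_0^\ell$ to $T\cF$ at the point $f_0^{(j-1)\ell}x$.

By the Oseledets theorem, we can choose $\ell\ge1/\vartheta$ so that, outside a set of volume $\vartheta$, the $i$-th singular value of every $A_j(x)$ is at most $e^{\ell(\lambda_i(x)+\vartheta)}$ for all $i$. Call such points $x$ good.

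For a good point, let $R_j$ be a rotation of $T\cF$ at $f_0^{j\ell}x$ which sends the image of the $i$-th singular direction of $A_j$ to the $(i+1)$-th singular direction of $A_{j+1}$, with $i$ taken mod $n$. In the product below, each direction meets every index $i$ exactly once. Therefore
\begin{equation}\label{prod}
\|A_nR_{n-1}A_{n-1}\cdots R_1A_1\|\le e^{n\ell(m(x)+\vartheta)}.
\end{equation}

The map $f_0$ has a positive exponent almost everywhere, so its periodic points form a null set. By Rokhlin's lemma, it has a tower of height $n\ell$ and volume at least $1-\vartheta$, whose base is independent of the set of good points. Approximate the good part of the base from inside by finitely many small disjoint compact sets, and thicken them slightly. We obtain open sets $O_a$ and good points $x_a\in O_a$ such that:
\begin{itemize}
\item the floors $f_0^iO_a$, $0\le i<n\ell$, have disjoint closures which miss $\cN$, and their total volume is $1-O(\vartheta)$;
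\item the $O_a$ are so small that \eqref{prod} at $x_a$ still holds, with $2\vartheta$ in place of $\vartheta$, when each $A_j$ is evaluated at any point of $O_a$ and the $R_j$ are slightly perturbed;
\item we have $m\ge m(x_a)-\vartheta$ on the floors over $O_a$, outside a set of total volume $O(\vartheta)$.
\end{itemize}

For $1\le j<n$, take foliated coordinates $(\bar u,x)$ on the floor $f_0^{j\ell}O_a$ in which $\mu$ has constant density and the leaf metric is nearly Euclidean. Fill this floor, up to a proportion $\vartheta$, with finitely many tiny disjoint cylinders, each the product of a $\bar u$-interval and a round ball.

In each cylinder, let $Y$ be an infinitesimal rotation of the balls with exponential $R_j$, multiplied by a cut-off function of $\bar u$ and of the radius. We take the cut-off equal to $1$ on an inner cylinder of relative volume $1-\vartheta$. Then $\|D\exp Y|_{T\cF}\|=O(1/\vartheta)$. By Lemma \ref{box}, $Y=Y_\xi$ for some $\xi$. The field $Y$ is $C^0$-small when the cylinders are small.

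The map $\exp Y$ preserves every floor, so $f_1$ has the same tower as $f_0$. Define a function $w$ as follows. On the $f_1$-orbit segment of length $n\ell$ from a base point $x$, put
\[w=\frac1{n\ell}\log\|Df_1^{n\ell}(x)|_{T\cF}\|.\]
Outside the tower, put $w=\log\|Df_1|_{T\cF}\|$.

Since $\ell\ge1/\vartheta$, we have $w\le O(1)$. On a segment over $O_a$ which passes through inner cylinders at all $n-1$ rotations, we have $w\le m(x_a)+2\vartheta$. Hence $\int(w-m)^+d\vol=O(\vartheta)$. By submultiplicativity, $\chi_{f_1}$ is at most the Birkhoff average of $w$ under $f_1$. Integrating over $A$ and taking $\vartheta$ small proves the lemma.
\end{proof}

The curve $W^u(p)$ is connected and is not contained in $V$. So it has a point outside $U\cup V$. Choose a compact arc $J\subset W^u(p)$ around $p$, with $f_0^{-1}J\subset J$, which ends just beyond this point.

Choose a foliated box $B$ around the same point, with the following properties. Its closure misses $U\cup V\cup Z\cup f_0^{-1}J$. The arc $J$ crosses each of its plaques once. The box is so small that an additional leafwise isotopy supported in $B$ leaves a margin in $(A_1)$.

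Put $\eta=\vol(B)/10$. Choose $c>0$ such that $\int_A|m|\,d\vol\le3c$ implies $\vol(A)<\eta$. Apply Lemma \ref{tower} with
\[\kappa=c\eta,\qquad\cN=(M\setminus M_*)\cup\cT(f_0)\cup J.\]
The set $\cN$ is null by Lemma \ref{escape} and $(A_3)$. By $(\dagger)$, we obtain an admissible map $f_1$ with $\cT(f_1)=\cT(f_0)$ and $J\subset W^u(p)$.

For the invariant set $A=\{\chi_{f_1}>-2c\}$, the lemma gives $\int_A|m|\,d\vol\le3c$. So $\vol(A)<\eta$, and a second use of the lemma yields
\begin{equation}\label{small}
\int(\chi_{f_1}+2c)^+\,d\vol\le3c\eta .
\end{equation}

\subsection{Stable discs of uniform size}
For $x\in M_*$, let $\cF_\delta(x)$ be the set of endpoints of leafwise paths from $x$ of length less than $\delta$. For a map $f$ of the form \eqref{f}, put
\[\Phi_f(x)=\frac1k\log\sup_{y\in\cF_\delta(x)}\|Df^k(y)|_{T\cF}\|.\]
By \eqref{small} and dominated convergence, we can fix a large $k$ and then a small $\delta$ so that $f=f_1$ satisfies
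\begin{equation}\label{Phi}
\int(\Phi_f+2c)^+\,d\vol<4c\eta .
\end{equation}
Since the foliation is fixed, \eqref{Phi} is a $C^1$-open condition on $f$.

\begin{lemm}\label{block}
If an admissible map $f$ satisfies \eqref{Phi}, there is a set $\cB_f$ of volume greater than $1-4\eta$ such that $\chi_f(x)<0$ and $\cF_\delta(x)\subset W^s(x)$ for every $x\in\cB_f$.
\end{lemm}

\begin{proof}
Let $\cB_f$ be the set of regular points at which all Birkhoff sums of $\Phi_f+c$ under $f^k$ are non-positive, and let $A$ be its complement. The maximal ergodic theorem gives
\[0\le\int_A(\Phi_f+c)\,d\vol<-c\vol(A)+4c\eta .\]
Let $x\in\cB_f$, and take a leafwise path from $x$ of length less than $\delta$. By induction on $j$, its image under $f^{jk}$ has length less than
\[\delta\exp\Big(k\sum_{i<j}\Phi_f(f^{ik}x)\Big)\le\delta e^{-cjk}.\]
The same bound holds for vectors tangent to the leaf at $x$.
\end{proof}

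The map $f_1$ is hyperbolic on $\cB_{f_1}$, and $\vol(B\cap\cB_{f_1})>6\eta$. By Theorem \ref{hhtu}, a subset of $B\cap\cB_{f_1}$ of volume greater than $5\eta$ is covered by finitely many distinct ergodic components $\Lambda_i=\Lambda^s(p_i)\cap\Lambda^u(p_i)$. We keep only those which meet $B\cap\cB_{f_1}$ in positive volume. If some $p_i$ equals $p$, then $f_1$ is ergodic by Proposition \ref{Pu}, and there is only this one component.

For almost every $x\in\Lambda_i$, the orbit of $x$ returns to $\cB_{f_1}$, so $W^s(x)$ is an open subset of a leaf. The manifolds $W^u(p_i)$ are therefore curves. By the inclination lemma, $\omega$ vanishes on the tangent spaces of $W^s(p_i)$.

The orbit $p_i$ does not lie in $Z$, which consists of non-isolated fixed points. It is not a critical point of $\bar u$ either, since no smooth hypersurface through such a point lies in a level. So $W^s(p_i)$ is open in the leaves that contain it, and $W^u(p_i)$ is transverse to $\cF$.

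For almost every $x\in\Lambda_i$, the curves $W^u(p_i)$ cross $W^s(x)$. They therefore cross $\cF_\delta(f_1^jx)$ for all large $j$. By invariance of the volume, they cross $\cF_\delta(x)$ itself for almost every $x\in\Lambda_i$. So there are a compact set $B'\subset B$ and a finite union $\cJ$ of compact arcs of the $W^u(p_i)$, with $f_1^{-1}\cJ\subset\cJ$, such that
\begin{equation}\label{net}
\vol(B')>4\eta,\quad\text{and the interior of $\cJ$ crosses $\cF_\delta(x)$ for every }x\in B'.
\end{equation}
The same argument, with time reversed, shows that $W^s(p_i)$ passes arbitrarily close to almost every point of $\Lambda_i$. It therefore meets infinitely many plaques of $B$.

\subsection{Heteroclinic connections at no cost}

\begin{lemm}\label{connect}
There is an admissible map $f_*=\exp Y_\xi\circ f_1$, with $\xi$ supported in $B$, such that:
\begin{itemize}
\item $f_*$ satisfies \eqref{Phi};
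\item the $p_i$ are hyperbolic periodic orbits of $f_*$, and $\cJ$ lies in their unstable manifolds;
\item $W^u(p)$ meets every $W^s(p_i)$ transversally.
\end{itemize}
\end{lemm}

\begin{proof}
If the only $p_i$ is $p$, take $f_*=f_1$. Otherwise, choose distinct plaques $\Pi_i\subset\{\bar u=u_i\}$ of $B$, with $\Pi_i$ meeting $W^s(p_i)$. Let $a_i$ be the point $J\cap\Pi_i$.

The set $W^s(p_i)\cap\Pi_i$ is open in $\Pi_i$. So we can choose in it a non-periodic point $b_i\notin\cJ$ whose forward orbit misses all the $a_j$. Let $\cY$ be the closure of $\{f_1^jb_i:j\ge1,\text{ all }i\}$. The closed set $\cY\cup\cJ$ contains neither $a_i$ nor $b_i$, and it meets $\Pi_i$ in a countable set.

Since $n\ge2$, there is an arc in $\Pi_i$ from $a_i$ to $b_i$ which avoids this set. Near this arc, choose a compactly supported divergence-free field $v_i$ on $\Pi_i$ whose time-one map sends $a_i$ to $b_i$. In foliated coordinates in which $\mu$ is standard, put
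\[Y=\sum_i\chi\Big(\frac{\bar u-u_i}{\varepsilon}\Big)v_i,\qquad f_*=\exp Y\circ f_1,\]
where $\chi$ is a bump function with $\chi(0)=1$. By Lemma \ref{box}, $Y=Y_\xi$ for some $\xi$ supported in $B$.

For small $\varepsilon$, the support of $Y$ misses $\cY\cup\cJ\cup f_1^{-1}J$. So the $p_i$, the arcs $\cJ$ and the forward orbits of the $b_i$ are unchanged. The unstable manifold of $p$ now contains $\exp Y(J)$, which crosses $\Pi_i$ transversally at $b_i\in W^s(p_i)$.

By the choice of $B$, the map $f_*$ satisfies $(A_1)$. It has the same set $\cT$ as $f_1$, and agrees with $f_1$ near it. So it is admissible.

It remains to check \eqref{Phi}. The derivative of $\exp Y$ is large across the leaves, but \emph{along} the leaves it is bounded independently of $\varepsilon$. Hence $\Phi_{f_*}$ is uniformly bounded.

Moreover, $\Phi_{f_*}(x)=\Phi_{f_1}(x)$ unless one of the first $k$ images of $\cF_\delta(x)$ meets the support of $Y$. In that case, $x$ is joined to this support by a leafwise path of bounded length. By \eqref{double}, $\bar u(x)$ is then within $O(\varepsilon)$ of a fixed finite set. The volume of the set of such $x$ tends to zero with $\varepsilon$. Therefore \eqref{Phi} holds for small $\varepsilon$.
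\end{proof}

\begin{proof}[Proof of Proposition \ref{Ps}]
Let $f$ be admissible and $C^1$-close to $f_*$. Then \eqref{Phi} holds for $f$. The transverse intersections of Lemma \ref{connect} persist. By compactness, so does \eqref{net}, for the continuation of $\cJ$.

By Lemma \ref{block}, the set $B'\cap\cB_f$ has positive volume. For $x$ in this set, $d-1$ exponents are negative, and $W^s(x)\supset\cF_\delta(x)$ crosses some $W^u(p_i)$ transversally. Since $W^u(p)$ crosses $W^s(p_i)$ transversally, the inclination lemma shows that it also crosses $W^s(x)$ transversally. Thus $B'\cap\cB_f\subset\Lambda^s(p)$.
\end{proof}

\end{document}
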